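\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ft}{\mathbb{F}[[\theta]]}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\ua}{\underline{\boldsymbol{\alpha}}}
\newcommand{\ub}{\underline{\boldsymbol{\beta}}}
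\newcommand{\ug}{\underline{\boldsymbol{\gamma}}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\Kh}{\widetilde{Kh}}
\newcommand{\BN}{\widetilde{BN}}
\newcommand{\gr}{\mathrm{gr}}

\begin{document}
\title{Khovanov thin knots and the signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the reduced Khovanov homology of a knot, over the field with two elements, lies on a single diagonal, then this diagonal is the one given by the signature. To do so, we build the cube of resolutions of the branched double cover equivariantly, and obtain a spectral sequence from Bar-Natan homology to an equivariant Heegaard Floer homology. We also give a prime satellite knot that is thin in knot Floer homology but is not thin in Khovanov homology over any field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we determine the diagonal on which the Khovanov homology of a thin knot lies. Call a knot $K\subset S^{3}$ \emph{Khovanov thin} if its reduced Khovanov homology $\Kh(K)$ over $\F=\Z/2$ is supported in one value $\delta(K)$ of the grading $\delta=q/2-h$.

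\begin{thm}\label{thm:main}
If $K$ is Khovanov thin, then $\delta(K)=-\sigma(K)/2$, where $\sigma(K)$ is the signature.
\end{thm}

This equality was observed in the first computations of Khovanov homology \cite{BN02,Kho03}. It was proven for alternating knots by Lee \cite{Lee05}, and for quasi-alternating knots by Manolescu and Ozsv\'ath \cite{MO08}, who call a thin knot that satisfies it \emph{$\sigma$-thin}. Both proofs induct along skein triples of thin links. There are thin knots that are not quasi-alternating \cite{Gre10}, and to our knowledge it was open whether every thin knot is $\sigma$-thin.

By the universal coefficient theorem, a Khovanov thin knot is thin over $\Q$, on the same diagonal. Reduced Khovanov homology is nonzero in bidegree $(q,h)=(s,0)$, where $s$ is Rasmussen's invariant \cite{Ras10}. Hence we get the following.

\begin{cor}
If $K$ is Khovanov thin, then $s(K)=-\sigma(K)$ over $\F$ and over $\Q$, and $\Kh(K)$ is determined by the Jones polynomial and the signature. In particular, a topologically slice, Khovanov thin knot has $s=0$.
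\end{cor}

Let $Y(L)$ be the branched double cover of a link $L$. For a knot $K$, let $d(K)$ be the correction term of $Y(K)$ in its unique spin structure. The cover of a Khovanov thin knot is an L-space \cite{OS05}, and so Theorem \ref{thm:main} follows from the next two theorems. We prove the first one.

\begin{thm}\label{thm:formula}
If $K$ is Khovanov thin, then $\delta(K)=-d(K)-\frac{3}{4}\sigma(K)$.
\end{thm}

\begin{thm}[Lin, Ruberman, and Saveliev \cite{LRS23}]\label{thm:LRS}
If $Y(K)$ is an L-space, then $d(K)=-\sigma(K)/4$.
\end{thm}

For thin knots, Theorem \ref{thm:LRS} was conjectured by Manolescu and Owens \cite{MOw07}. It is proven in \cite{LRS23} for the monopole Fr{\o}yshov invariant, which equals $-d/2$ (see \cite{Ram18} and the references there).

Theorem \ref{thm:formula} comes from a spectral sequence. Let $G=\Z/2$ act on $Y(L)$ by the covering involution. Given a diagram of $L$, we construct a complex of $\F[G]$-modules whose homology is $\HF(Y(L))$. Denote its Borel homology, which is an $\Ft$-module, as $\HF_{G}(Y(L))$.

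\begin{thm}[Propositions \ref{prop:lift} and \ref{prop:E1}]\label{thm:ss}
For any link $L$ with a distinguished point, there is a spectral sequence of $\Ft$-modules
\[
\BN(m(L))\Rightarrow\HF_{G}(Y(L)),
\]
where $\BN(m(L))$ is the reduced Bar-Natan homology of the mirror over $\Ft$.
\end{thm}

This is an equivariant version of the spectral sequence of Ozsv\'ath and Szab\'o \cite{OS05}. Sarkar, Seed, and Szab\'o \cite{SSS17} constructed a combinatorial counterpart. Analogues modulo $\theta^{2}$, with conjugation in place of the covering involution, are due to Lin \cite{Lin19} and to Alishahi, Truong, and Zhang \cite{ATZ23}; these do not suffice for us, since we have to invert $\theta$. Equivariant Heegaard Floer homology of branched double covers was introduced by Hendricks, Lipshitz, and Sarkar \cite{HLS16}. A correction by $\frac{3}{4}\sigma$ also appears in the Seiberg--Witten invariant $q_{M}$ of Iida and Taniguchi \cite{IT24}.

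We prove Theorem \ref{thm:ss} by the method with which Nahm \cite{Nah25} iterates the unoriented skein exact triangle in unoriented link Floer homology (compare \cite{BL12}). Nahm builds the cube of resolutions as a twisted complex of attaching curves. The Floer homology between two such curves vanishes in positive degrees, and so once the edge maps commute on homology, all the higher homotopies exist. We apply this to the product of the cube with the cell decomposition of $S^{\infty}$. One induction then produces the cube, a homotopy coherent involution, and the compatibilities between them. Equivariant transversality is never needed.

The spectral sequence of \cite{Nah25} shows that Khovanov thin knots are also \emph{Floer thin}, i.e.\ that $\widehat{HFK}$ is supported in one $\delta$-grading. The converse is known to fail over $\F$ \cite[Example 7.1]{KWZ24}. Independently of the above, we show that it fails over every field.

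\begin{thm}\label{thm:example}
There is a prime satellite knot that is Floer thin over every field, and whose reduced Khovanov homology is not thin over any field.
\end{thm}

Over $\Q$, this answers a question of Kotelskiy, Watson, and Zibrowius \cite[Question 7.2]{KWZ24}. It also shows that the results of \cite{Dey19,PW20,Bod24}, that various satellites are not Floer thin, do not extend to all prime satellites, as was suggested in \cite{PW20}.

\subsection{Organization}

Sections \ref{sec:borel} and \ref{sec:setup} contain the preliminaries and the setup. The twisted complexes are built in Section \ref{sec:twisted}. We study the module structure on their homology in Section \ref{sec:actions}, and gradings in Section \ref{sec:gradings}. Theorems \ref{thm:ss}, \ref{thm:formula}, and \ref{thm:example} are proven in Sections \ref{sec:iterate}, \ref{sec:thin}, and \ref{sec:example}, respectively.

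\subsection{Future directions}

We neither prove nor use that $\HF_{G}(Y(L))$ is independent of choices, or that it agrees with the invariant of \cite{HLS16}. We do not know whether Theorem \ref{thm:main} holds for knots that are only thin over $\Q$, or whether its analogue holds for Floer thin knots.

\subsection{Conventions and notations}

Coefficients are in $\F$ unless stated otherwise. The right handed trefoil has $\sigma=-2$, $\delta=1$, and $d=1/2$. All Heegaard Floer complexes are hat versions, and we write $CF$ for $\widehat{CF}$. Complexes are ungraded unless a grading is specified. The letter $\tau$ always denotes the generator of $G$.

\section{\label{sec:borel}Borel homology}

A \emph{$G$-complex} is a complex $(C,\partial)$ with a chain involution $\tau$. Define
\[
B(C):=(C[[\theta]],D),\quad D:=\partial+\theta(1+\tau),\quad H_{G}(C):=H(B(C)),\quad T_{G}(C):=\theta^{-1}H_{G}(C).
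\]
A \emph{norm} is a map between $G$-complexes of the form $f+\tau f\tau$, where $f$ is a chain map.

\begin{lem}\label{lem:borel}
Let $C,C'$ be $G$-complexes.
\begin{enumerate}
\item $\tau$ acts as the identity on $H_{G}(C)$, and a norm induces zero on $T_{G}$.
\item An $\Ft$-linear chain map $B(C)\to B(C')$ that is a quasi-isomorphism modulo $\theta$ is a quasi-isomorphism.
\item If $\dim H(C)$ is finite, then $H_{G}(C)$ is the sum of $\Ft^{r}$ and $m$ nonzero cyclic torsion modules, where $r+2m=\dim H(C)$. The reduction map $H_{G}(C)\to H(C)$ is onto if and only if $m=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we have $[D,d/d\theta]=1+\tau$ and $[D,f]=\theta(f+\tau f\tau)\tau$. Statement (2) holds since the $\theta$-adic filtration is complete. For (3), retract $C$ onto $H(C)$. By homological perturbation, $B(C)$ is homotopy equivalent to a \emph{minimal model} $(H(C)[[\theta]],\sum_{j\ge1}\theta^{j}D_{j})$, where $D_{1}=1+\tau_{*}$. Now use that $\Ft$ is a principal ideal domain.
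\end{proof}

Suppose that $C$ contains a quasi-isomorphic $G$-subcomplex that is $\Q$-graded, with $\deg\partial=-1$ and $\deg\tau=0$. Let $\deg\theta=-1$. Then $D_{j}$ has degree $j-1$, and $H_{G}(C)$ and $T_{G}(C)$ are completions of graded modules. For $x\neq0$, let $\deg x$ be the highest degree in which $x$ has a nonzero component.

An equivariant chain map $\mu:C\otimes C'\to C''$ gives a \emph{cup product}
\[
x\theta^{i}\cup y\theta^{j}:=\mu(\tau^{j}x\otimes y)\theta^{i+j}.
\]
This satisfies the Leibniz rule, and by Lemma \ref{lem:borel} (1) it induces $\Ft$-bilinear pairings on $H_{G}$ and $T_{G}$. It factors through $B(C\otimes C')$. Hence, the pairings only depend on $\mu$ up to equivariant homotopy, and the pairing on $T_{G}$ does not change if we add a norm to $\mu$.

\section{\label{sec:setup}The setup and the Heegaard diagram}

\subsection{Matchings}

Let $S\subset S^{3}$ be a sphere with a set $\bp$ of $2g+2$ points, one of which is called $z$. Let $\Sigma\to S$ be the double cover branched along $\bp$, with covering involution $\tau$. Note that $\tau$ fixes $z$ and acts on $H_{1}(\Sigma;\Z)$ by $-1$.

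A \emph{matching} $\ba$ is a set of $g+1$ disjoint arcs in $S$ with endpoints $\bp$. The $g$ arcs that miss $z$ lift to $g$ circles, which form an attaching curve on $(\Sigma,z)$. Fix disjoint, thin, $\tau$-invariant annuli around these circles. Given two matchings $\ba,\bb$, push them to opposite sides of $S$ to get a link $L(\ba,\bb)$. The two attaching curves form a Heegaard diagram of $Y(\ba,\bb):=Y(L(\ba,\bb))$.

Fix a $\tau$-invariant one-form $\lambda$ on $\Sigma\setminus z$ with $d\lambda>0$. An attaching curve is \emph{exact} if $\lambda$ integrates to zero over each of its circles. The above circles are exact, since $\tau$ reverses them. A \emph{translate} of $\ba$ is an exact attaching curve that consists of one core circle of each annulus. By Stokes' theorem, any Heegaard diagram of exact attaching curves is weakly admissible.

\subsection{\label{subsec:diagram}The matchings of a link diagram}

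Consider a connected diagram on $S$ of a link $L$, with $n\ge1$ crossings. Choose a small disk around each crossing, and a short arc of the diagram around the distinguished point. Let $\bp$ consist of the $4n$ points where the diagram meets the boundaries of the disks, and the two endpoints of the short arc, one of which is $z$. Thus $g=2n$. We use the following matchings.
\begin{itemize}
\item $\ba$ is the part of the diagram outside the disks and the short arc.
\item $\bb_{v}$, for $v\in\{0,1\}^{n}$, consists of the short arc and the $v$-resolutions in the disks.
\item $\bc$ consists of the short arc and two arcs near each disk that give the crossing when they are pushed off $S$. One is a diagonal of the disk, and the other goes around an endpoint of this diagonal.
\end{itemize}
We label the resolutions as in \cite{OS05}, so that the unlinks $L_{v}:=L(\ba,\bb_{v})$ form Khovanov's cube for $m(L)$. We have $L(\ba,\bc)=L$. The links $L(\bb_{v},\bb_{v'})$ and $L(\bb_{v},\bc)$ are unlinks.

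\subsection{The \texorpdfstring{$A_{\infty}$}{A-infinity}-category}

We will consider countable, partially ordered sets of translates, on which $G$ acts freely, preserving the order, by $\ga\mapsto\tau\ga$. The curves $\ga$ and $\tau\ga$ are incomparable, and so for generic translates, the curves of any chain $\ga_{0}<\cdots<\ga_{k}$ are in general position.

As in \cite{Nah25}, these are the objects of a directed $A_{\infty}$-category with morphism spaces $CF(\ga,\ga')$ for $\ga<\ga'$. The maps $\mu_{k}$ count rigid holomorphic polygons with $n_{z}=0$. We choose generic, coherent families of almost complex structures by induction on the length of the chain. Since $G$ acts freely on chains, we can make the choice for one chain in each orbit and transport it by $\tau$. Then $G$ acts strictly: $\tau$ commutes with every $\mu_{k}$. This way of getting a strict action is taken from Seidel \cite{Sei08}.

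\subsection{Gradings}

Call a generator \emph{torsion} if its ${\rm Spin}^{c}$-structure is torsion, and let $\gr$ be its absolute grading. If $(\ga,\ga')$ represents $\#^{m}S^{1}\times S^{2}$, then the non-torsion summands of $CF(\ga,\ga')$ are acyclic, and we call $\gr-m/2$ the \emph{normalized grading}. The homology vanishes in positive normalized gradings, and in normalized grading $0$ it is spanned by one class $\Theta$.

A polygon $\psi$ determines a ${\rm Spin}^{c}$-structure $\mathfrak{s}_{z}(\psi)$ on the four-manifold associated to its chain, compatibly with splicing \cite[Section 8]{OS04}. Suppose that $\psi$ is counted by $\mu_{k}$, that its vertices are torsion, and that all the inputs except possibly one, $\mathbf{x}$, belong to connected sums of $S^{1}\times S^{2}$'s. Filling these in with one-handlebodies gives a ${\rm Spin}^{c}$ cobordism $(W,\mathfrak{t})$. If $\mathbf{y}$ is the output and $N$ is the sum of the normalized gradings of the inputs other than $\mathbf{x}$, then
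\begin{equation}\label{eq:grading}
\gr(\mathbf{y})-\gr(\mathbf{x})=N+k-2+\frac{c_{1}(\mathfrak{t})^{2}-2\chi(W)-3\sigma(W)}{4}.
\end{equation}
For triangles, this is the grading formula of \cite[Section 7]{OS06}. For the polygons that we use, it follows by cutting $\psi$ into triangles.

\begin{lem}\label{lem:graded}
Let $\ga_{0}<\cdots<\ga_{k}$ either all define the same handlebody, or define the handlebodies of $\bb_{v_{0}},\dots,\bb_{v_{k}}$ for some $v_{0}\le\cdots\le v_{k}$. Then $\mu_{k}$ preserves the torsion summands, and has degree $k-2$ in the normalized grading. Also, $\mu_{2}(\Theta\otimes\Theta)=\Theta$ on homology.
\end{lem}

\begin{proof}
Let $\mathbf{x}$ be the first input. Then $W$ consists of $j\ge0$ two-handles, each of which cancels an $S^{1}\times S^{2}$ summand of the incoming end. The restriction of $H^{2}(W;\Z)$ to this end is injective, and so $c_{1}(\mathfrak{t})=0$. Hence the output is torsion, and the last term of Equation (\ref{eq:grading}) is $-j/2$. Such a cobordism sends $\Theta$ to $\Theta$ \cite[Section 6]{OS05}.
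\end{proof}

\section{\label{sec:twisted}Equivariant twisted complexes}

Let $Q$ be a poset in which only finitely many elements lie above any given element. A \emph{twisted complex} $\ub$ over $Q$ consists of attaching curves $\be_{q}$, ordered as in $Q$, and elements $\zeta_{qq'}\in CF(\be_{q},\be_{q'})$, such that for all $q<q'$,
\begin{equation}\label{eq:MC}
\sum_{q=q_{0}<\cdots<q_{k}=q'}\mu_{k}(\zeta_{q_{0}q_{1}}\otimes\cdots\otimes\zeta_{q_{k-1}q_{k}})=0.
\end{equation}
If the curves of $\ua$ precede those of $\ub$, let
\[
CF(\ua,\ub):=\prod_{q}\bigoplus_{q'}CF(\al_{q},\be_{q'}).
\]
As usual, the differential $\partial$ and the composition $\mu_{2}$ are defined by inserting $\zeta$'s in all possible ways. They are well-defined by the finiteness condition on the posets.

Let $P=\{e_{j}^{\pm}:j\ge0\}$ be the set of cells of $S^{\infty}$, where a cell of higher dimension is \emph{smaller} than a cell of lower dimension. Let $\tau$ exchange $e_{j}^{+}$ and $e_{j}^{-}$. Define the rank on $P$ and on $\{0,1\}^{n}\times P$ as $\rho(e_{j}^{\pm})=-j$ and $\rho(v,e_{j}^{\pm})=|v|-j$. In both posets, there are exactly two elements strictly between $q<q'$ if $\rho(q')-\rho(q)=2$.

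\begin{prop}\label{prop:twisted}
Let $Q=P$ and let the $\be_{q}$'s be translates of one matching, or let $Q=\{0,1\}^{n}\times P$ and let $\be_{(v,e)}$ be a translate of $\bb_{v}$. Assume $\be_{\tau q}=\tau\be_{q}$. Then, there is a twisted complex over $Q$ such that
\begin{enumerate}
\item $\zeta_{qq'}$ is torsion, and has normalized grading $\rho(q')-\rho(q)-1$;
\item $\zeta_{qq'}$ represents $\Theta$ if $q<q'$ are consecutive; and
\item $\zeta_{\tau q,\tau q'}=\tau\zeta_{qq'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Following \cite{Nah25}, we induct on $l=\rho(q')-\rho(q)$. Since $G$ acts freely on pairs $q<q'$, it suffices to treat one pair in each orbit and use (3) for the other. For $l=1$, choose any cycle as in (1) and (2). For $l\ge2$, let $\omega$ be the sum of the terms of Equation (\ref{eq:MC}) with $k\ge2$. It is a cycle by the $A_{\infty}$-relations and the induction hypothesis. By Lemma \ref{lem:graded}, it is torsion and has normalized grading $l-2$. If $l=2$, then $[\omega]=\Theta+\Theta=0$. If $l>2$, then the homology vanishes in this grading. Hence we can choose $\zeta_{qq'}$ with $\mu_{1}(\zeta_{qq'})=\omega$.
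\end{proof}

We call such a twisted complex over $P$ a \emph{model} of the matching, and one over $\{0,1\}^{n}\times P$ an \emph{equivariant cube}. The restriction $\ub_{v}$ of an equivariant cube to $\{v\}\times P$ is a model of $\bb_{v}$. If $\ua,\ub$ are models or equivariant cubes, then $CF(\ua,\ub)$ is a $G$-complex, and $\mu_{2}$ is equivariant. Let $\ub^{0}\subset\ub$ be the subcomplex that lies over $e_{0}^{+}$.

\begin{lem}\label{lem:contract}
The restriction $CF(\ua,\ub)\to CF(\ua^{0},\ub)$ and the inclusion $CF(\ua^{0},\ub^{0})\to CF(\ua^{0},\ub)$ are quasi-isomorphisms.
\end{lem}

\begin{proof}
Using the cube filtration, reduce to the case of models. Exhaust a model by the subcomplexes over the hemispheres $\{e_{j}^{+}\}\cup\{e_{i}^{\pm}:i<j\}$. For $j\ge1$, the $j$th subquotient is the cone of $\Theta$ from the translate at $e_{j}^{+}$ to the translate at $e_{j-1}^{-}$, and so it pairs with any attaching curve to give an acyclic complex. Hence the second map is a direct limit of quasi-isomorphisms, and the first is an inverse limit of surjective quasi-isomorphisms.
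\end{proof}

\begin{defn}
For models $\ua,\ub$ of $\ba,\bb$, write $H_{G}(\ba,\bb)$ and $T_{G}(\ba,\bb)$ for $H_{G}$ and $T_{G}$ of $CF(\ua,\ub)$. In the setting of Subsection \ref{subsec:diagram}, let $\HF_{G}(Y(L)):=H_{G}(\ba,\bc)$.
\end{defn}

By Lemma \ref{lem:contract}, the homology of $CF(\ua,\ub)$ is $\HF(Y(\ba,\bb))$. Since the $\zeta$'s are torsion, this complex splits along the ${\rm Spin}^{c}$-structures of $Y(\ba,\bb)$. Give a torsion generator of $CF(\al_{q},\be_{q'})$ the degree $\gr+\rho(q)-\rho(q')$. Then $\partial$ has degree $-1$ by Equation (\ref{eq:grading}), and $\tau$ has degree $0$. If $L(\ba,\bb)$ is a knot or an unlink, then the span of the homogeneous elements is a quasi-isomorphic $G$-subcomplex, by the proof of Lemma \ref{lem:contract} applied in each degree. Thus, in these cases, $H_{G}(\ba,\bb)$ and $T_{G}(\ba,\bb)$ are graded in the sense of Section \ref{sec:borel}.

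\section{\label{sec:actions}The basepoint actions}

For each $p\in\bp\setminus z$, choose an arc in $S$ from $p$ to $z$ whose interior misses $\bp$. Let $\ell_{p}\subset\Sigma$ be its preimage, with either orientation. These loops generate $H_{1}(\Sigma)$, and $\tau\ell_{p}=-\ell_{p}$. We assume that the translates are in general position with them.

Let $\ua,\ub$ be models or equivariant cubes. For a polygon $\psi$ that contributes to the differential of $CF(\ua,\ub)$, let $a_{p}(\psi)\in\Z$ be the intersection number of $\ell_{p}$ with the union of the sides of $\psi$ that lie on curves of $\ua$. Let $A_{p}$ be the operator obtained from $\partial$ by counting each $\psi$ with weight $a_{p}(\psi)$. On $\HF$, this is the usual homology action of $[\ell_{p}]$. Formally let $A_{z}:=\theta$, and define
\[
R:=\Ft[\{A_{p}\}_{p\neq z}]/(\{A_{p}^{2}+\theta A_{p}\}_{p}).
\]

\begin{prop}\label{prop:module}
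The operators $A_{p}$ make $H_{G}(CF(\ua,\ub))$ an $R$-module, and the cup products are $R$-bilinear. The same holds for the subquotients of the cube filtration.
\end{prop}

\begin{proof}
The number $a_{p}$ is additive under splicing. It vanishes for a polygon all of whose sides belong to $\ua$, since the boundary of a two-chain has zero intersection number with $\ell_{p}$. Hence, weighting $\psi$ by $\prod_{p}(1+y_{p})^{a_{p}(\psi)}$ gives a differential over the ring of power series in the $y_{p}$'s. Let $H_{p}$ and $H_{pq}$ be the operators with weights $\binom{a_{p}}{2}$ and $a_{p}a_{q}$. Expanding the square of this differential to second order, we get
\[
[\partial,A_{p}]=0,\quad[\partial,H_{pq}]=[A_{p},A_{q}],\quad[\partial,H_{p}]=A_{p}^{2}.
\]
We have $a_{p}(\tau\psi)=-a_{p}(\psi)$. Thus $A_{p}$ and $H_{pq}$ commute with $\tau$. On the other hand, $\binom{-a}{2}=\binom{a}{2}+a$, and so $\tau H_{p}\tau=H_{p}+A_{p}$. Therefore
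\[
[D,H_{p}]=A_{p}^{2}+\theta A_{p}\tau,
\]
and $A_{p}^{2}=\theta A_{p}$ on $H_{G}$ by Lemma \ref{lem:borel} (1).

Now consider $\mu_{2}$ for $\ua<\ub<\ug$. Weighting its polygons by $a_{p}$ gives an equivariant homotopy between $A_{p}\mu_{2}$ and $\mu_{2}(A_{p}\otimes{\rm Id})$. Since the whole boundary of a polygon has zero intersection number with $\ell_{p}$, we can equally define $A_{p}$ using the sides on the second twisted complex. Hence, weighting by the sides on $\ug$ gives an equivariant homotopy between $A_{p}\mu_{2}$ and $\mu_{2}({\rm Id}\otimes A_{p})$. All of these operators respect the cube filtration.
\end{proof}

\begin{lem}\label{lem:arc}
If $p,q$ are the endpoints of an arc of $\ba$ or of $\bb$, then $A_{p}+A_{q}=\theta$ on $H_{G}(\ba,\bb)$.
\end{lem}

\begin{proof}
By the previous paragraph, the two cases are symmetric; say that the arc belongs to $\ba$. First assume $p,q\neq z$, and let $\ell=\ell_{p}+\ell_{q}$. A circle of $\ba$ meets $\ell_{p}$ in pairs of points exchanged by $\tau$, and also in $p$ if it passes through $p$. Hence it has even intersection number with $\ell$. Thus, on each annulus $N_{j}$ of $\ba$, there is a locally constant function $f_{j}:N_{j}\setminus\ell\to\F$ that jumps by one across $\ell$. The function $f_{j}\circ\tau+f_{j}$ is constant. Evaluating it near a fixed point shows that it is $1$ on the annulus that contains $p$ and $q$, and $0$ on the others.

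Let $f$ be the operator that multiplies a generator $\mathbf{x}=(x_{j})_{j}$ by $\sum_{j}f_{j}(x_{j})$. The sides on $\ua$ of a polygon from $\mathbf{x}$ to $\mathbf{y}$ form a path in each $N_{j}$ between $x_{j}$ and $y_{j}$. Hence $[\partial,f]=A_{p}+A_{q}$. Since $\tau f\tau=f+1$, we get $[D,f]=A_{p}+A_{q}+\theta\tau$.

If $q=z$, apply the same argument to $\ell=\ell_{p}$. Now $\tau f\tau=f$, and so $A_{p}=0$ on homology, as required.
\end{proof}

Let $R(\ba,\bb)$ be the quotient of $R$ by the relations of Lemma \ref{lem:arc}.

\begin{lem}\label{lem:unlink}
If $L(\ba,\bb)$ is an unlink, then $\Theta\in\HF(Y(\ba,\bb))$ has a unique homogeneous lift $\Theta\in H_{G}(\ba,\bb)$, and this freely generates $H_{G}(\ba,\bb)$ over $R(\ba,\bb)$.
\end{lem}

\begin{proof}
Let the unlink have $k+1$ components. In the minimal model, $D_{1}\Theta=0$ since $\Theta$ is the only nonzero class in its degree, and $D_{j}\Theta=0$ for $j\ge2$ since $D_{j}$ raises the degree. Hence $\Theta$ has a homogeneous lift, which is unique since there are no classes of higher degree. As $\Theta$ generates $\HF(\#^{k}S^{1}\times S^{2})$ under the homology action, the reduction map is onto. Thus $H_{G}(\ba,\bb)$ is free of rank $2^{k}$ over $\Ft$, by Lemma \ref{lem:borel} (3). So is $R(\ba,\bb)$, and the map $r\mapsto r\Theta$ is onto by Nakayama's lemma.
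\end{proof}

As in Lee's theory \cite{Lee05}, inverting $\theta$ gives a splitting along orientations. For $\epsilon:\bp\to\F$ with $\epsilon(z)=1$, let
\[
e_{\epsilon}:=\prod_{p\neq z}\left(\theta^{-1}A_{p}+1+\epsilon(p)\right)\in\theta^{-1}R.
\]
These are orthogonal idempotents whose sum is $1$. Say that $\epsilon$ \emph{orients} a matching if it takes different values at the two ends of each arc. Lemmas \ref{lem:arc} and \ref{lem:unlink} give the following.

\begin{cor}\label{cor:support}
We have $e_{\epsilon}T_{G}(\ba,\bb)=0$ unless $\epsilon$ orients both $\ba$ and $\bb$. If it does and $L(\ba,\bb)$ is an unlink, then $e_{\epsilon}\Theta$ is a basis of $e_{\epsilon}T_{G}(\ba,\bb)$ over $\F((\theta))$.
\end{cor}

\begin{rem}\label{rem:oriented}
In Subsection \ref{subsec:diagram}, an $\epsilon$ that orients $\bc$ orients $\bb_{v}$ for exactly one $v$, which is the oriented resolution.
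\end{rem}

\section{\label{sec:gradings}Gradings after inverting \texorpdfstring{$\theta$}{theta}}

The map $\mu_{2}$ is a sum over ${\rm Spin}^{c}$-structures, and so it is in general not homogeneous. It becomes homogeneous once $\theta$ is inverted.

\begin{prop}\label{prop:degree}
Let $\ba,\bb,\bc$ be any matchings such that $L(\ba,\bb)$ and $L(\bb,\bc)$ are unlinks, and $L(\ba,\bc)$ is an unlink or a knot. Let $W$ be the associated cobordism from $Y(\ba,\bb)$ to $Y(\ba,\bc)$. Then,
\[
-\cup\Theta:T_{G}(\ba,\bb)\to T_{G}(\ba,\bc)
\]
is homogeneous of degree $-(2\chi(W)+3\sigma(W))/4$.
\end{prop}

\begin{proof}
Let $\Lambda_{\ba}\subset H_{1}(\Sigma;\Z)$ be the span of the circles of $\ba$, and let $X$ be the four-manifold of the Heegaard triple. Then
\[
H_{2}(X;\Z)=\ker\left(\Lambda_{\ba}\oplus\Lambda_{\bb}\oplus\Lambda_{\bc}\to H_{1}(\Sigma;\Z)\right),
\]
and $\tau$ acts on this group by $-1$. Let $\psi$ be a polygon that contributes to
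\[
\mu_{2}:CF(\ua,\ub)\otimes CF(\ub,\ug)\to CF(\ua,\ug).
\]
The vertices of $\psi$ between two translates of the same matching are torsion. Hence $c_{1}(\mathfrak{s}_{z}(\psi))$ vanishes on the periodic domains between such translates, and descends to a homomorphism $c(\psi):H_{2}(X;\Z)\to\Z$. We have $c(\tau\psi)=-c(\psi)$. Since $\mathfrak{s}_{z}$ is compatible with splicing, $c(\psi)$ does not change if we splice in a polygon that involves at most two of $\ua,\ub,\ug$. Thus $\mu_{2}=\sum_{c}\mu_{2}^{c}$ is a sum of chain maps, and $\tau\mu_{2}^{c}\tau=\mu_{2}^{-c}$.

Choosing one element of each pair $\{c,-c\}$ with $c\neq0$ exhibits $\mu_{2}+\mu_{2}^{0}$ as a norm. Hence we may compute the cup product on $T_{G}$ using $\mu_{2}^{0}$. If $c(\psi)=0$, then $c_{1}(\mathfrak{t})$ is torsion, and so the proposition follows from Equation (\ref{eq:grading}).
\end{proof}

\begin{lem}\label{lem:Lspace}
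Let $K=L(\ba,\bc)$ be a knot such that $Y(K)$ is an L-space. Then $H_{G}(\ba,\bc)$ has rank one, and any generator of $H_{G}(\ba,\bc)/{\rm Tors}\subset T_{G}(\ba,\bc)$ has degree $d(K)$. The torsion submodule has dimension at least $(\det K-1)/2$ over $\F$.
\end{lem}

\begin{proof}
The group $H^{2}(Y(K);\Z)$ has odd order $\det K$, and $\tau$ acts on it by $-1$. Hence $\tau$ fixes the spin structure and permutes the other ${\rm Spin}^{c}$-structures freely. On the sum of the other summands of $CF(\ua,\ug)$, the identity is a norm, and so $T_{G}$ vanishes. The spin summand has homology $\F$, in degree $d(K)$, and so its $H_{G}$ is $\Ft$, generated in that degree. The last statement follows from Lemma \ref{lem:borel} (3), since $1+2m=\det K$.
\end{proof}

\section{\label{sec:iterate}Iterating the unoriented skein exact triangle}

Return to the setting of Subsection \ref{subsec:diagram}. Choose a model $\ua$ of $\ba$, an equivariant cube $\ub$, and a model $\ug$ of $\bc$, in this order. Let
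\[
\mathcal{C}:=CF(\ua,\ub),\quad\mathcal{H}:=CF(\ub,\ug).
\]
Both $G$-complexes have a finite filtration by $|v|$, with subquotients $CF(\ua,\ub_{v})$ and $CF(\ub_{v},\ug)$, respectively.

\subsection{The cube computes the branched double cover}

We use the following form of \cite[Theorem 4.1]{OS05}, which is what its proof gives (compare \cite{Nah25}). Consider a Heegaard diagram subordinate to a framed link with $n$ components. Let $\ub'$ be the twisted complex over $\{0,1\}^{n}$ formed by the attaching curves for the first two slopes of the surgery triads, with $\Theta$ on the edges and no other components. Let $\ga'$ be the attaching curve for the third slopes. Then there is a cycle $u'\in CF(\ub',\ga')$, which does not depend on $\al$, such that
\[
\mu_{2}(-\otimes u'):CF(\al,\ub')\to CF(\al,\ga')
\]
is a quasi-isomorphism. The cycle $u'$ is a composite of $n$ morphisms of twisted complexes, one for each application of the exact triangle.

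\begin{lem}\label{lem:OS}
There is a cycle $\bar{u}\in\mathcal{H}$, which does not depend on $\ba$, such that $\mu_{2}(-\otimes\bar{u}):\mathcal{C}\to CF(\ua,\ug)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The preimage of a neighborhood of a crossing disk is a torus with two boundary components, and each of the three matchings has two circles in it. Keep one circle of each, such that the three corresponding arcs form a triangle. Slide the other circle over it, to a fixed boundary component. The kept circles lie in a punctured torus and pairwise intersect once. Hence, after taking small translates, we get $\ub'$ and $\ga'$ as above. A common area preserving isotopy with suitable flux makes all their curves exact.

Apply the induction of Proposition \ref{prop:twisted}, without the action, to the poset $\{0,1\}^{n}\times\{0,1\}$, starting with $\ub^{0}$ and $\ub'$ on the two faces. We get a cycle in $CF(\ub^{0},\ub')$ whose component at each vertex is $\Theta$, and so it induces quasi-isomorphisms. Compose it with $u'$ and with $\Theta\in CF(\ga',\ug^{0})$. Finally, use Lemma \ref{lem:contract} to transfer the resulting class in $H(CF(\ub^{0},\ug^{0}))$ to $H(\mathcal{H})$.
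\end{proof}

Lemma \ref{lem:graded} does not apply to chains that involve all three slopes, and so we cannot make $\bar{u}$ equivariant by a grading argument. We use the basepoint actions instead.

\begin{prop}\label{prop:lift}
There is a class $u\in H_{G}(\mathcal{H})$, which does not depend on $\ba$, such that $-\cup u:H_{G}(\mathcal{C})\to H_{G}(\ba,\bc)$ is an isomorphism.
\end{prop}

\begin{proof}
The cube filtration gives a spectral sequence of $R$-modules from $\bigoplus_{v}T_{G}(\bb_{v},\bc)$ to $T_{G}(\mathcal{H})$. By Corollary \ref{cor:support} and Remark \ref{rem:oriented}, each $e_{\epsilon}$ is nonzero on at most one vertex. Hence all the differentials vanish. By Lemma \ref{lem:unlink},
\[
\dim_{\F((\theta))}T_{G}(\mathcal{H})=\sum_{v}\dim_{\F}\HF(Y(\bb_{v},\bc))\ge\dim_{\F}H(\mathcal{H}).
\]
Thus $H_{G}(\mathcal{H})\to H(\mathcal{H})$ is onto, by Lemma \ref{lem:borel} (3). Let $u$ be a lift of $[\bar{u}]$. Modulo $\theta$, the map $-\cup u$ is homotopic to $\mu_{2}(-\otimes\bar{u})$, and so Lemma \ref{lem:borel} (2) applies.
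\end{proof}

\subsection{The Bar-Natan chain complex}

Bar-Natan's theory \cite{BN05} is given by the Frobenius algebra $\Ft[X]/(X^{2}+\theta X)$, with $\Delta(1)=X\otimes1+1\otimes X+\theta$. To get the reduced complex, set $X=0$ on the circle with the distinguished point. The differential, $X$, and $\theta$ all have $\delta$-degree $-1$, and setting $\theta=0$ gives the reduced Khovanov complex. For a knot, $\BN$ has rank one over $\Ft$ \cite{Tur06}.

\begin{prop}\label{prop:E1}
The page $(E_{1},d_{1})$ of the spectral sequence given by the cube filtration on $B(\mathcal{C})$ is the reduced Bar-Natan complex of $m(L)$. On the summand $H_{G}(\ba,\bb_{v})$, we have
\begin{equation}\label{eq:delta}
\delta=\deg+(n_{+}-|v|)/2,
\end{equation}
where $n_{+}$ is the number of positive crossings of the diagram of $m(L)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:unlink}, $E_{1}=\bigoplus_{v}R(\ba,\bb_{v})\Theta$. Orient the edges of the diagram as the boundary of the black regions of a checkerboard coloring. For one of the two colorings, this gives a function $\epsilon_{0}$ with $\epsilon_{0}(z)=1$ that orients $\ba$ and every $\bb_{v}$. Let $X_{p}:=A_{p}+\epsilon_{0}(p)\theta$. The relations of $R(\ba,\bb_{v})$ become $X_{p}^{2}=\theta X_{p}$, $X_{z}=0$, and $X_{p}=X_{q}$ for $p,q$ on the same circle of $L_{v}$. This identifies the underlying modules. If $L_{v}$ has $k+1$ components, then $\deg\Theta=k/2$, whereas the element $1$ has $\delta$-grading $(k+n_{+}-|v|)/2$. This gives Equation (\ref{eq:delta}).

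For an edge $v<v'$, the components $\zeta$ from $\ub_{v}$ to $\ub_{v'}$ form a homogeneous, invariant cycle that represents $\Theta\in H_{G}(\bb_{v},\bb_{v'})$. Hence the edge map is $F=-\cup\Theta$. It is $R$-linear, and so it is determined by $F(\Theta)$. It is homogeneous by Proposition \ref{prop:degree}, since its target is torsion-free. Modulo $\theta$, it is Khovanov's map \cite[Section 6]{OS05}.

For a merge, it follows that $F(\Theta)=\Theta$. For a split, let $p,q$ be the ends of an arc of $\bb_{v}$ at the crossing; they lie on the two new circles. Let $y=X_{p}+X_{q}$. Then $F(\Theta)=(y+c\theta)\Theta$ for some $c\in\F$. Since $y$ acts as zero on the source, $0=y(y+c\theta)\Theta=(1+c)\theta y\Theta$. Hence $c=1$.
\end{proof}

\section{\label{sec:thin}Thin knots}

In this section, we prove Theorem \ref{thm:formula}. Let $L=K$ be a Khovanov thin knot. Then $\dim\Kh(m(K))=\det K=:2m+1$, and $Y(K)$ is an L-space.

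\subsection*{Step 1: the tower survives}

Cancel the Khovanov differential in the Bar-Natan complex. We get a differential $\sum_{j\ge1}\theta^{j}\partial_{j}$ on $\Kh(m(K))[[\theta]]$, where $\partial_{j}$ has $\delta$-degree $j-1$. Since $K$ is thin, $\partial_{j}=0$ for $j\ge2$. Since the homology has rank one,
\[
E_{2}=\Ft\{\xi\}\oplus\F^{m},
\]
where $\xi$ has $\delta$-grading $\delta(m(K))=-\delta(K)$ and lies in a single cube degree $|v|=k$.

Since $\theta^{-1}E_{2}$ is one-dimensional, the image of $d_{r}$ is torsion for $r\ge2$. Hence ${\rm Tors}\,E_{r+1}$ is a subquotient of ${\rm Tors}\,E_{r}$, and it is strictly smaller if $d_{r}\neq0$. Also, the associated graded module of ${\rm Tors}\,H_{G}(\mathcal{C})$ embeds in ${\rm Tors}\,E_{\infty}$. By Proposition \ref{prop:lift} and Lemma \ref{lem:Lspace},
\[
m\le\dim_{\F}{\rm Tors}\,H_{G}(\mathcal{C})\le\dim_{\F}{\rm Tors}\,E_{\infty}\le\dim_{\F}{\rm Tors}\,E_{2}=m.
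\]
Thus $E_{2}=E_{\infty}$, and the associated graded module of $H_{G}(\mathcal{C})/{\rm Tors}$ is exactly $\Ft\{\xi\}$.

Let $\mathcal{C}_{\ge k}\subset\mathcal{C}$ be the subcomplex given by $|v|\ge k$, and let $x\in H_{G}(\mathcal{C}_{\ge k})$ be a lift of $\xi$. Then $x$ generates $H_{G}(\mathcal{C})/{\rm Tors}$. By Proposition \ref{prop:lift} and Lemma \ref{lem:Lspace}, in $T_{G}(\ba,\bc)$ we have
\begin{equation}\label{eq:d}
\deg(x\cup u)=d(K).
\end{equation}

\subsection*{Step 2: reduction to the oriented resolution}

Let $\epsilon$ be the unique function with $\epsilon(z)=1$ that orients $\ba$ and $\bc$, and let $o\in\{0,1\}^{n}$ be the oriented resolution. By Corollary \ref{cor:support} and Remark \ref{rem:oriented}, the direct summand $e_{\epsilon}\theta^{-1}E_{1}$ of $(\theta^{-1}E_{1},d_{1})$ is the line $e_{\epsilon}T_{G}(\ba,\bb_{o})$. Hence this line is all of $\theta^{-1}E_{2}$. In particular, $k=|o|$, and $e_{\epsilon}$ acts on $T_{G}(\mathcal{C})$ as the identity. Let $x_{o}$ be the image of $\xi$ in this line. It is nonzero and homogeneous, and by Equation (\ref{eq:delta}),
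\begin{equation}\label{eq:xo}
\deg x_{o}=-\delta(K)-(n_{+}-|o|)/2.
\end{equation}

Similarly, let $\mathcal{H}_{\le k}\subset\mathcal{H}$ be the subcomplex of morphisms that vanish on $\ub_{v}$ for $|v|>k$. Since $e_{\epsilon}T_{G}(\bb_{v},\bc)=0$ for $v\neq o$, the inclusion and the projection induce isomorphisms
\[
e_{\epsilon}T_{G}(\mathcal{H})\xleftarrow{\ \simeq\ }e_{\epsilon}T_{G}(\mathcal{H}_{\le k})\xrightarrow{\ \simeq\ }e_{\epsilon}T_{G}(\bb_{o},\bc).
\]
Under these, $e_{\epsilon}u$ corresponds to $fe_{\epsilon}\Theta$ for some $f\in\F((\theta))$, which only depends on $u$ and $\epsilon$.

Along the $\ub$-sides of a polygon, the vertex $v$ of the cube can only increase. Hence, on $\mathcal{C}_{\ge k}\otimes\mathcal{H}_{\le k}$, the map $\mu_{2}$ only counts polygons whose $\ub$-sides belong to a single $\ub_{v}$ with $|v|=k$. In other words, it factors through $\bigoplus_{|v|=k}CF(\ua,\ub_{v})\otimes CF(\ub_{v},\ug)$. By Proposition \ref{prop:module}, we get
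\begin{equation}\label{eq:reduce}
x\cup u=x\cup e_{\epsilon}u=f\cdot(x_{o}\cup\Theta)\in T_{G}(\ba,\bc).
\end{equation}
In particular, $f\neq0$.

\subsection*{Step 3: the degrees}

The cobordism $W$ associated to $(\ba,\bb_{o},\bc)$ consists of $n$ two-handles. It is the double cover of $[0,1]\times S^{3}$, branched along the $n$ oriented bands from $L_{o}$ to $K$. If we cap off $L_{o}$ with disks, we get the surface given by Seifert's algorithm, pushed into $B^{4}$. Its branched double cover has signature $\sigma(K)$ \cite{KT76}, and is the union of $W$ and a one-handlebody. Hence $\chi(W)=n$ and $\sigma(W)=\sigma(K)$. Proposition \ref{prop:degree} and Equations (\ref{eq:d}), (\ref{eq:xo}), and (\ref{eq:reduce}) give
\begin{equation}\label{eq:final}
\delta(K)+d(K)+\frac{3}{4}\sigma(K)=\deg f-\frac{n+n_{+}-|o|}{2}.
\end{equation}

\subsection*{Step 4: the constant}

The right hand side of Equation (\ref{eq:final}) only depends on $\ub$, $\ug$, $u$, and $\epsilon$. Hence we can compute it using any other knot diagram with the same oriented crossings, as long as the knot is thin.

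Define a matching $\ba'$, outside the crossing disks and the short arc, as follows. At each disk, join two adjacent points on which $\epsilon$ differs by a small arc. Each disk, and also the short arc, now has one free point with $\epsilon=0$ and one with $\epsilon=1$. Connect these $n+1$ pieces cyclically by disjoint arcs, each of which joins two different values of $\epsilon$. Then $\epsilon$ orients $\ba'$, and $L(\ba',\bc)$ is an unknot with $n$ kinks.

Add a model of $\ba'$ to the category, incomparable with $\ua$. Equation (\ref{eq:final}) holds for this unknot, with the same right hand side. The left hand side is now zero. This proves Theorem \ref{thm:formula}, and hence Theorem \ref{thm:main}. \qed

\begin{rem}
It is not enough to assume that $Y(K)$ is an L-space, since Step 1 needs the torsion of $E_{2}$ to be as small as possible. For instance, $Y(T_{3,4})$ is an L-space and $s=-\sigma=6$, but $Y(9_{42})$ is also an L-space, and $9_{42}$ has $s=0$ and $|\sigma|=2$.
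\end{rem}

\section{\label{sec:example}A Floer thin satellite knot}

In this section, we prove Theorem \ref{thm:example}. For knots $J,J'$ and integers $k,k'$, plumb two annuli with cores $J,J'$ and self-linking numbers $k,k'$, and call the boundary $K(J,k;J',k')$. Let $T$ be the right handed trefoil, let $U$ be the unknot, and let
\[
K_{0}:=K(T,2;m(T),-2).
\]

\subsection{Knot Floer homology}

By \cite{CHS22}, the extremal knot Floer homology of a Murasugi sum is the tensor product of the extremal groups of the summands, as Maslov graded vector spaces, up to a shift determined by the numbers of link components.

The twisted Whitehead double $K_{1}:=K(T,2;U,-1)$ has $\widehat{HFK}(K_{1},1)=\F^{2}_{(-1)}$ \cite{Hed07}, where the subscript is the Maslov grading. Hence $\widehat{HFK}(m(K_{1}),1)=\F^{2}_{(3)}$. The figure-eight knot $4_{1}=K(U,1;U,-1)$ has $\widehat{HFK}(4_{1},1)=\F_{(1)}$. The knots $K_{0}\#4_{1}$ and $K_{1}\#m(K_{1})$ bound Murasugi sums of the same four annuli, and so
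\[
\widehat{HFK}(K_{0},1)=\F^{4}_{(1)},\quad\text{and by symmetry,}\quad\widehat{HFK}(K_{0},-1)=\F^{4}_{(-1)}.
\]

Consider the spectral sequence from $\widehat{HFK}(K_{0})$ to $\HF(S^{3})=\F_{(0)}$. Its differentials lower the Alexander grading, and lower the Maslov grading by one. Hence any class of $\widehat{HFK}(K_{0},0)$ that cancels has Maslov grading $0$, and so does any class that survives. Thus $K_{0}$ is Floer thin over $\F$, and $\widehat{HFK}(K_{0},0)=\F^{9}_{(0)}$.

The extremal groups are torsion-free over $\Z$, since this holds for $K_{1}$ and the rank of the extremal group is multiplicative under Murasugi sums over every field \cite{Ni06}. (For $K_{1}$, the Seifert surface complement is, after a product decomposition, the exterior of the L-space knot $T$ with two sutures of slope $2$, whose sutured Floer homology has rank two over every field.) By the universal coefficient theorem, the above argument applies over every field.

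\subsection{The Jones polynomial}

In Kauffman bracket skein theory, the two strands of a band decompose into the Jones--Wenzl idempotents on zero and two strands. Tying the band into $J$ with framing $k$ fixes the first term, and multiplies the second by $x=t^{-2k}V_{2}(J)$. Here, $V_{2}$ is the normalized colored Jones polynomial for the three-dimensional representation.

Hence the Jones polynomial of $K(J,k;J',k')$ is affine in each of $x$ and $x'$. It equals $1$ if $x=1$ or $x'=1$, since an unknotted band with framing zero gives the unknot. So it is $1+c(t)(x-1)(x'-1)$, and we can find $c(t)$ from $K(U,-1;U,-1)=T$, whose Jones polynomial is $1-(1-t)(1-t^{3})$. We get
\[
V(K(J,k;J',k'))=1-\frac{(1-t)(1-t^{3})}{(1-t^{2})^{2}}(x-1)(x'-1).
\]
We have $V_{2}(T)=t^{2}+t^{5}-t^{7}+t^{8}-t^{9}-t^{10}+t^{11}$. Thus, for $K_{0}$,
\[
x-1=(1-t^{2})(t^{-2}+t+t^{4}-t^{5}),\quad x'(t)=x(t^{-1}).
\]
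Writing $[j]=t^{j}+t^{-j}$, we obtain
\[
V(K_{0})=3-3[1]+2[2]-[4]+[5]-[7]+2[8]-[9].
\]

If reduced Khovanov homology is thin over some field, then the coefficients of the even powers of $t$ in the Jones polynomial all have the same sign. The coefficients of $t^{2}$ and $t^{4}$ show that this fails for $K_{0}$.

Finally, $K_{0}$ is prime since it has genus one. It lies in a solid torus with core $T$, which follows the first band and swallows the second. If $K_{0}$ were contained in a ball in this solid torus, it would be $K(U,2;m(T),-2)$, whose Jones polynomial is different by the above formula. Also, $K_{0}\neq T$. Hence $K_{0}$ is a satellite knot. \qed

\end{document}
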